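\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}

\title{Long-range order in two-dimensional $O(N)$ ferromagnets\\ with switched bonds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the Mermin--Wagner theorem fails when the couplings may depend on
time. For every $N\ge2$ there is a deterministic schedule for switching the
nearest-neighbour bonds of $\Z^2$ on and off under which the Langevin dynamics of the
$O(N)$ ferromagnet, at a positive temperature, keeps a magnetization close to one for all
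times. The couplings are bounded, symmetric and ferromagnetic, and neither feedback nor an
external field is used. No schedule has this effect in dimension one, or in the harmonic
approximation in dimension two.
\end{abstract}

\section{Introduction}

The theorem of Mermin and Wagner \cite{MW} is the basic obstruction to order in the plane:
at thermal equilibrium, short-range interactions cannot break a continuous symmetry. It has
been proved in great generality \cite{DS,Pf,ISV}, and for the $O(N)$ model it holds for
arbitrary bounded nearest-neighbour couplings. For plane rotators it also applies to the
Langevin dynamics, whose stationary measures in two dimensions are Gibbs measures \cite{HS}.

Since the work of Vicsek et al.\ \cite{Vi} and of Toner and Tu \cite{TT}, the obstruction
has been expected to disappear out of equilibrium. Order has been predicted for
self-propelled particles, for two-temperature dynamics \cite{BR}, for spins in a shear flow
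\cite{NMS} and for non-reciprocal interactions \cite{Da,LKM}. These predictions rest on
simulations, linearization or perturbative renormalization. For compact spins such evidence
can mislead, because rare defects may destroy an order that is perturbatively stable
\cite{BCS,slips}. Tasaki \cite{Ta} proved that mobility does not produce order under
detailed balance. He noted the scarcity of rigorous results on the ordered side, and asked
which violations of detailed balance lead to symmetry breaking. We know of no published
proof of order for a planar lattice of sphere-valued spins with bounded local isotropic
interactions and independent thermal noise.

Here we consider a very mild violation of detailed balance. The spins
$\sigma_x\in\Sp:=S^{N-1}$ sit on the lattice and follow the usual Langevin equation
\begin{equation}\label{sde}
d\sigma_x=\sum_{y\sim x}J_{xy}(t)\big[\sigma_y-(\sigma_x\cdot\sigma_y)\sigma_x\big]dt
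+\sqrt2\,(I-\sigma_x\sigma_x^{T})\circ dB_x ,
\end{equation}
where the $B_x$ are independent Brownian motions in $\R^N$. The couplings
$J_{xy}(t)=J_{yx}(t)\ge0$ are bounded and prescribed in advance. At each instant the
generator is reversible for the Hamiltonian $-\sum J_{xy}(t)\,\sigma_x\cdot\sigma_y$ at
temperature one, and none of these Hamiltonians has a magnetized Gibbs state. The problem
is whether their succession can sustain a magnetization. We show that it can, for every
$N\ge2$, with couplings that take only the values $0$ and $J$.

The schedule makes the lattice act as an analog circuit that copies, moves and averages
directions. Protection by redundancy goes back to von Neumann \cite{vN}. The closest earlier
construction is Tsirelson's automaton \cite{Ts}, which is inhomogeneous in space and time
and stores one bit forever; G\'acs \cite{Ga} later found a homogeneous one. A direction,
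unlike a bit, cannot be restored exactly. Its small errors have to cancel, and any bias
would accumulate. We therefore use nested series--parallel blocks, each with a single input
and a single output, so that symmetry alone makes every block unbiased. The error recursion
is that of the hierarchical lattices of \cite{BO}, and the outer structure resembles the
transient tree that Doyle and Snell embed in $\Z^3$ \cite{DoS}. Multiscale averaging of
group elements is also used in \cite{Ab}. The main difficulty is to fit the nested blocks
into $2+1$ dimensions with bounded speeds and with their branches far apart.

Section 2 contains two elementary lemmas and Section 3 the statements. In Section 4 we
realize circuits by switching bonds. In Section 5 we build circuits that carry a direction
for an arbitrary time with a small error. The two theorems are proved in Sections 6 and 7.

\section{Notation and preliminaries}

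We write $\rho$ for the geodesic distance on $\Sp$, $|\cdot|$ for the Euclidean norm, and
$\|\cdot\|$ for the maximum norm on $\Z^2$ and $\Z^2\times\Z$. Integer parts of vectors are
taken coordinatewise. The positive constants $c,C$ may change from line to line.

For bounded measurable couplings, \eqref{sde} has Lipschitz coefficients of finite range
and is well posed. A spin whose bonds are all off is called \emph{free}. It performs a
spherical Brownian motion, independent of the other spins, with
$\E\sigma(t)=e^{-(N-1)t}\sigma(0)$. Its transition density is smooth, and for $t\ge1$ its
law is within $Ce^{-t}$ of the uniform law in total variation.

\subsection{Channels and geodesic means}

\begin{defn}
A random direction $X$ is \emph{centred at $\omega\in\Sp$ with error $u$} if
$\E X=(1-u)\omega$. A \emph{channel} is a Markov kernel on $\Sp$ that commutes with $O(N)$.
\end{defn}

For such an $X$ we have $\E|X-\omega|^2=2u$ and $\E\rho(X,\omega)^2\le5u$. The output of a
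channel is centred at its input, with an error that does not depend on the input. Under
composition the factors $1-u$ multiply, so errors are subadditive.

Given directions $X_1,\dots,X_p$ and positive weights $\alpha_j$ of sum one, put
$\beta_j=\alpha_j/(\alpha_1+\dots+\alpha_j)$. Let $Y_1=X_1$, and obtain $Y_j$ by moving from
$Y_{j-1}$ a fraction $\beta_j$ of the way along a shortest geodesic to $X_j$. We call
$Y=Y_p$ the \emph{geodesic mean}; it is the inductive mean of \cite{St}.

\begin{lemma}\label{mean}
For every $p$ there is $u_p>0$ with the following property. If $X_1,\dots,X_p$ are
independent and centred at $\omega$ with errors at most $u\le u_p$, and all
$\alpha_j\le2/p$, then $1-\E\,Y\cdot\omega\le15u/p$.
\end{lemma}

\begin{proof}
Put $\rho_j=\rho(X_j,\omega)$ and $Y_0=\omega$. The triangle inequality through $X_j$ gives
\begin{equation}\label{tri}
\rho(Y_j,\omega)\le(1-\beta_j)\rho(Y_{j-1},\omega)+2\rho_j ,
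\end{equation}
and through $Y_{j-1}$ it gives $\rho(Y_j,\omega)\le2\rho(Y_{j-1},\omega)+\beta_j\rho_j$.
Using the second bound for $j=i$ and the first for the other indices, we get
\[
\rho(Y,\omega)\le\alpha_i\rho_i+4\sum_{j\ne i}\rho_j\qquad\text{for every } i.
\]
A geodesic of length $L$ stays within $L^2$ of its linearly parametrized chord. Hence
$\bar X=\sum\alpha_jX_j$ satisfies $|Y-\bar X|\le C_p\sum\rho_j^2$. We use this when all
$\rho_j\le r$, and the previous display otherwise:
\[
|Y-\omega|^2\le2|\bar X-\omega|^2+C_pr^2\sum_j\rho_j^2
+\sum_i\mathbf 1_{\{\rho_i>r\}}\Big(2\alpha_i^2\rho_i^2+C_p\sum_{j\ne i}\rho_j^2\Big).
\]
Now $\E|\bar X-\omega|^2\le u^2+2u\sum\alpha_j^2$, $\sum\alpha_j^2\le2/p$ and
$\mathbb P(\rho_i>r)\le5u/r^2$. By independence, the choice $r^2=\sqrt u$ yields
$\E|Y-\omega|^2\le28u/p+C_pu^{3/2}$.
\end{proof}

\subsection{Pulses}

A \emph{pulse} on a finite connected set $V\subset\Z^2$ is a sequence of joins. We start
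from the partition of $V$ into single sites, and join two adjacent classes at a time until
one class is left. The pulse is \emph{executed} by switching on, for the $j$-th join, all
bonds inside the new class, at strength $J$ and for a time $\theta_j/J$. The joins are
executed one after another.

The \emph{ideal value} $Y(\sigma)$ of the pulse is defined as follows. The class $\{x\}$
carries the direction $\sigma_x$. When two classes are joined, their union carries the
geodesic mean of their directions, with weights proportional to their sizes. Then
$Y(\sigma)$ is the direction carried by $V$. For almost every $\sigma$ no antipodal pair
occurs, since under the uniform law disjoint classes carry independent uniform directions.
The map $Y$ commutes with $O(N)$. A pulse that adds the sites one by one to a single growing
class is called a \emph{holding pulse}.

\begin{lemma}\label{pulse}
Given a pulse and $\eta,K>0$, there are durations $\theta_j$ such that the following holds
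for every $\theta\ge\sum\theta_j$ and all large $J$, when the pulse is executed within a
time interval of length $\theta/J$.
\begin{itemize}
\item[(i)] If the initial configuration $\sigma$ on $V$ has density at most $K$, then with
probability at least $1-\eta$ all spins of $V$ end within $\eta$ of $Y(\sigma)$.
\item[(ii)] If all spins of $V$ start within $r\le1$ of a direction $\omega$, then with
probability at least $1-\eta$ they stay within $r+\eta$ of $\omega$ throughout.
\end{itemize}
\end{lemma}

\begin{proof}
After rescaling time by $J$, the noise has size $J^{-1/2}$ on a fixed time interval. By
Gronwall's lemma it suffices to treat the equation without noise.

Consider a join of two classes that are exactly aligned, at an angle $\alpha<\pi$ from each
other. The spins stay on a great circle, and their angles solve
$\dot\phi_x=\sum_{y\sim x}\sin(\phi_y-\phi_x)$, where $y$ ranges over the new class. This
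gradient flow preserves $\sum\phi_x$ and the constraints $0\le\phi_x\le\alpha$. By
inspecting a maximal $\phi_x$, we see that its only equilibria under these constraints are
constants. So all spins converge to the weighted geodesic mean.

Now let $\theta_1\to\infty$, then $\theta_2\to\infty$, and so on. Flows over finite times
are continuous. Hence for almost every $\sigma$ the iterated limit of the final
configuration is aligned at $Y(\sigma)$, and bounded convergence gives (i). For (ii), note
that $\min_x\sigma_x\cdot\omega$ is nondecreasing along the flow as long as it is positive.
\end{proof}

\section{Statement of the main results}

Densities of subsets of $\Z^2$ are taken along the boxes $[-L,L]^2$.

\begin{thm}\label{main}
Let $N\ge2$ and $\varepsilon>0$. For every sufficiently large $J$ there are deterministic
couplings $J_{xy}(t)=J_{yx}(t)\in\{0,J\}$ on the nearest-neighbour bonds of $\Z^2$, and a set
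$\Lambda\subset\Z^2$ of lower density at least $1-\varepsilon$, with the following
properties. The couplings change only at a discrete periodic set of times. For every
$e\in\Sp$, the solution of \eqref{sde} with $\sigma_x(0)=e$ for all $x$ satisfies
\[
\E\,\sigma_x(t)\cdot e\ge1-\varepsilon\qquad\text{for all }x\in\Lambda\text{ and all }t\ge0 .
\]
\end{thm}

In particular the mean magnetization per site is at least $1-3\varepsilon$ at all times, and
$\E\,\sigma_x(t)\cdot\sigma_y(t)\ge1-4\varepsilon$ for all $x,y\in\Lambda$. The next result,
proved by classical methods, shows that two is the lowest possible dimension and that the
effect is nonlinear.

\begin{thm}\label{nogo}
Let $J_{xy}(t)=J_{yx}(t)\in[0,J]$ be any deterministic measurable nearest-neighbour
couplings.
\begin{itemize}
\item[(i)] On $\Z$, every solution of \eqref{sde} satisfies
$|\E\sigma_x(t)|\le C(\log t)^{-1/2}$ for $t\ge2$.
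\item[(ii)] On $\Z^2$, the real-valued solution of
$d\phi_x=\sum_{y\sim x}J_{xy}(t)(\phi_y-\phi_x)dt+\sqrt2\,dB_x$, $\phi(0)=0$, satisfies
$\E\phi_x(t)^2\ge c\log\log t$ for large $t$.
\end{itemize}
The constants depend only on $N$ and $J$.
\end{thm}

\begin{remark}
The schedule in Theorem \ref{main} is hierarchical. It is neither translation invariant nor
periodic in time, and the required $J$ is very large. We make no claim about the homogeneous
models cited in the Introduction.
\end{remark}

\section{Circuits and their realization}

We fix once and for all
\[
q=2^8,\qquad Q=q^6,\qquad m=q^9,\qquad \nu=q^5/2,\qquad n=\nu^2 .
\]
Thus $m^{2/3}=Q$, $Q^{5/6}=2\nu$, $n\le Q^2$ and $30m/n\le1/2$.

A \emph{circuit of range $R$} is a set of \emph{points} $(a,t)\in\Z^2\times\Z_{\ge0}$
connected by \emph{gates}. A gate of step $t$ has between $1$ and $n$ inputs at time $t-1$,
and between $1$ and $n$ outputs at time $t$. They all lie within spatial distance $R$ of its
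first input. Each point with $t>0$ is an output of exactly one gate, and each point is an
input of at most one gate.

\subsection{The schedule of a circuit}

Let $\ell$ be a large integer and $M=\ell^2$. Sites with a coordinate divisible by $\ell+1$
are \emph{street sites}. The other sites form $\ell\times\ell$ \emph{squares}. The
\emph{tile} of $a\in\Z^2$ is $2(\ell+1)a+[0,2\ell+1]^2$. We number three of its four squares
$0,1,2$, and represent the point $(a,t)$ by the square numbered $t\bmod3$.

Time is divided into \emph{cycles}. A cycle consists of an interval of length $h$ in which
all spins are free, followed by a \emph{slot} of length $\theta/J\le h$ in which pulses are
executed. Here $1/h$ is an integer. A \emph{phase} consists of $\ell/h$ cycles, and a step
of $P+1$ phases, where $P=(2R+1)^2$. Each gate is assigned to one of the first $P$ phases of
its step, according to the position of its first input modulo $2R+1$. The last phase is kept
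for Section 6.3.

In the last slot of its phase, the gate executes its \emph{main pulse}, in four stages:
\begin{enumerate}
\item each input square is joined into one class, site by site;
\item the street sites of the tiles within distance $R$ of the first input are added to the
first input square, one by one;
\item the other input squares are joined to this class, one after another;
\item the sites of the output squares are added, one by one.
\end{enumerate}
In every earlier slot of the step, each input square receives a holding pulse. In every
later slot, each output square receives one. Simultaneous pulses act on disjoint sets. The
\emph{value} of a point $(a,t)$ with $t>0$ is the ideal value of the last pulse on its
square in step $t$.

The sites added in stages 2 and 4 are the \emph{auxiliary sites} of the gate. The
\emph{previous user} of such a site is the last gate that involved it in a pulse before this
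main pulse. Its \emph{lag} is $t-t'$, where $t$ and $t'$ are the steps of the gate and of
the previous user. If there is no previous user we put $t'=0$.

\subsection{Modifications}

To analyse the dynamics we modify it in two ways. To \emph{reset} an auxiliary site is to
replace its spin by an independent uniform one at the start of the slot of the main pulse.
To \emph{idealize} a pulse is to set all its spins, at the end of the slot, equal to its
ideal value. The \emph{cost} of a modification is the supremum, over all slots, of the total
variation distance by which it changes the law of the configuration at the start of the
slot. For any value $Y$ and any $\omega\in\Sp$, a modification changes $\E\,Y\cdot\omega$ by
at most twice its cost.

\begin{lemma}\label{gate}
Let $R$ and $\delta>0$ be given. Choose, in this order, $\ell$ large, $h$ small, suitable
durations for the pulses, and $J$ large. Then the following holds for every circuit of range
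$R$, whatever the initial configuration and the modifications already made.
\begin{itemize}
\item[(a)] Resetting any set of auxiliary sites of one gate, all of lag at least $\Delta$,
costs at most $\delta e^{-\Delta}$.
\item[(b)] Idealizing any set of pulses of one gate costs at most $\delta$.
\item[(c)] Suppose that a gate has all its auxiliary sites reset and all its pulses
idealized, and that each of its $p$ input squares is aligned at the start of the step. Then
it applies a channel to each input direction, takes a geodesic mean with weights at most
$2/p$, applies a channel to the result, and applies one more channel for each output. These
channels are independent and have errors at most $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) There are at most $C\ell^2$ auxiliary sites. Each one concerned has been free for a time
at least $\ell\max(1,\Delta-1)\ge\ell(1+\Delta)/3$. The cost is therefore at most
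$C\ell^2e^{-\ell(1+\Delta)/3}$.

(c) A free interval followed by an ideal holding pulse acts on an aligned square as a
channel. By Lemma \ref{mean} its error is at most $15Nh/M$, provided $Nh\le u_M$. Over one
step these errors sum to at most $15N(P+1)/\ell$. Adding an independent uniform spin to a
class of size $j-1$ is also a channel, and it moves the direction by at most $\pi/j$. So
stages 2 and 4 are channels of error at most $\sum_{j>M}\pi^2/(2j^2)\le5/M$. Stage 2 adds
only $O(\ell)\le M$ sites, which gives the bound on the weights in stage 3.

(b) With $\ell$ and $h$ fixed, there are finitely many pulses up to translation. Given the
configuration at the start of a cycle, the spins of a pulse have a bounded density at the
start of the slot. By Lemma \ref{pulse}(i), the real and ideal outcomes are within $\eta$ of
each other with probability $1-\eta$. After the next free interval their laws differ by at
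most $C(\ell,h)\eta$ in total variation. A gate has at most $n(P+1)\ell/h$ pulses, so it
suffices to take $\eta$ small.
\end{proof}

A set of gates is \emph{isolated} if each of their auxiliary sites is reset, unless its
previous user belongs to the set. Such a set depends on the rest of the system only through
its input squares. Disjoint isolated sets are driven by disjoint collections of resets and
Brownian increments.

\section{Wires}

\subsection{Slowly nested words}

A \emph{word} is a finite sequence of dots and correctly matched brackets. We place a word
of length $T$ on a time interval $I_0=[t_0,t_0+T]$, one letter for each step. A pair of
brackets at steps $a<b$ is \emph{open} at the times in $[a,b-1]$. Its \emph{content} is the
word between the two brackets, which occupies that interval. At time $t$, let
$I_1\supset\dots\supset I_{H}$, with $H=H(t)$, be the intervals of the open pairs, and put
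\[
d_j(t)=1+\operatorname{dist}(t,\partial I_j),\qquad
G(t)=\max_{1\le i\le H}Q^id_i(t)^{1/2},
\]
with $G=0$ if $H=0$. The word is \emph{admissible} if $G\le d_0$ and the content of each pair
is admissible. Equivalently,
\begin{equation}\label{adm}
Q^{i-j}d_i(t)^{1/2}\le d_j(t)\qquad\text{for }0\le j<i\le H(t).
\end{equation}
A concatenation of admissible words is admissible. The \emph{top-level} dots and pairs of a
word are those not enclosed in any pair.

\begin{lemma}\label{word}
For every $T\ge1$ there is an admissible word of length $T$ with at most one top-level pair
and $Q^{15}$ top-level dots, in which the content of every pair has at most $m+4$ top-level
pairs and $2mQ^{15}$ top-level dots.
\end{lemma}

\begin{proof}
Put $\tau_r=Q^{3r+10}$. By induction on $T$ we construct, for all $r\ge0$, admissible words
$W(T,r)$ of length $T$ such that
\begin{equation}\label{ind}
G\le T^{2/3},\qquad Q^rG\le\tau_r+d_0 .
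\end{equation}

Suppose first that $T\le Q^2\tau_{r+1}=Q^{3r+15}$. If $r=0$, take $T$ dots. If $r\ge1$, take
$W(T,0)$, which is constructed first. Then $Q^rG\le Q^rT^{2/3}\le\tau_r$.

Suppose now that $T>Q^2\tau_{r+1}$, and set
\[
W(T,r)=U\,(\,W_1W_2\cdots W_m\,)\,U,\qquad U=W(\tau_{r+1},0).
\]
The lengths $T_i$ of the $W_i$ are as equal as possible, so that $T/(2m)\le T_i\le T/m$. We
take $W_i=W(T_i,r+1)$ for $i\in\{1,m\}$, and $W_i=W(T_i,0)$ otherwise.

On the two copies of $U$ we have $G\le d_0$, $G\le\tau_{r+1}^{2/3}\le T^{2/3}$ and
$Q^r\tau_{r+1}^{2/3}\le\tau_r$. On the interval of $W_i$ we have $d_0=\tau_{r+1}+1+d_1$ and
$G=Q\max(d_1^{1/2},G_i)$, where $G_i$ is the function $G$ of $W_i$. The first inequality in
\eqref{ind} holds there because $QT^{1/2}\le T^{2/3}$ and $Q(T/m)^{2/3}=T^{2/3}$. Moreover
$Q^rG\le d_0$ there, since
\begin{align*}
Q^{r+1}d_1^{1/2}&\le Q^{2r+2}+d_1\le d_0,\\
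Q^{r+1}G_i&\le\tau_{r+1}+d_1\le d_0&&\text{for }i\in\{1,m\},\\
Q^{r+1}G_i&\le Q^{r+1}(T/m)^{2/3}\le T/(2m)\le d_1&&\text{for }1<i<m.
\end{align*}
The last line uses $T\ge8mQ^{3r+3}$. This proves admissibility and \eqref{ind}.

By construction, $W(T,0)$ has at most one top-level pair and $Q^{15}$ top-level dots. Every
$W(T,r)$ has at most three and $2Q^{15}$, respectively. Hence $W(T,0)$ has the required
properties.
\end{proof}

\subsection{Embedding in space-time}

Take a word from Lemma \ref{word} and a path $\gamma:I_0\cap\Z\to\Z^2$ with steps of norm at
most $V_0$. They define a circuit, which we call a \emph{wire}. Its points at time $t$ are
indexed by the addresses $\xi=(\xi_1,\dots,\xi_{H(t)})$, with $\xi_i\in\{0,\dots,\nu-1\}^2$.
A dot is a gate from each address to itself. An opening bracket is a gate from each address
to its $n$ extensions, and a closing bracket is the reverse. The point with address $\xi$ is
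placed at
\[
\gamma(t)+\Big\lfloor4\sum_{i=1}^{H(t)}o_i(t)\,\xi_i\Big\rfloor,\qquad
o_i=\mu_i^{5/6},\qquad \mu_i=\min_{0\le j\le i}Q^{j-i}d_j .
\]

\begin{lemma}\label{emb}
Let $R\ge V_0+13\nu$. A wire is a circuit of range $R$, and every input of one of its gates
is within distance $R$ of every output. At each time:
\begin{itemize}
\item[(i)] all points are within $\min(2d_0^{5/6},d_0/4)$ of $\gamma(t)$;
\item[(ii)] two points whose addresses first differ at index $i$ are at least $d_i^{5/12}$
apart;
\item[(iii)] at most $d_j^2$ points share given values of $\xi_1,\dots,\xi_j$, for
$0\le j\le H$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{adm}, $d_i^{1/2}\le\mu_i\le d_i$. Also $\mu_{i+1}\le\mu_i/Q$, so
$o_{i+1}\le o_i/(2\nu)$ and $(\nu-1)\sum_{j>i}o_j\le o_i/2$. This gives (i), because
$d_0\ge Q$ when $H\ge1$. It also shows that the distance in (ii) is at least
$2o_i-1\ge o_i$. Part (iii) follows from $n^{H-j}\le Q^{2(H-j)}\le d_j^2$.

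Suppose that $H'$ pairs are open at both $t$ and $t+1$. For $i\le H'$, the quantity $\mu_i$
changes by at most one and is at least $Q^{H'-i}$. So $o_i$ changes by at most $q^{i-H'}$,
and these changes sum to at most $2$. A pair that has just opened or is about to close has
$o_i=1$. The bounds on the range follow.
\end{proof}

\subsection{The error of a wire}

\begin{prop}\label{wire}
Let $0<v\le u_n/(2m)$, and let $\delta$ in Lemma \ref{gate} be small enough in terms of $v$
and $R$. Consider an isolated wire of any length, with any further modifications, whose
first square is initially aligned. Then the map from its input direction to the value of its
last point is a channel of error at most $2v$.
\end{prop}

\begin{proof}
A \emph{block} consists of an opening gate, the matching closing gate, and the $n$ branches
between them. An isolated block with aligned input is a channel, because the dynamics and
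both modifications commute with $O(N)$. We prove by induction on its length that its error
is at most $v$.

Divide a block $\mathcal B$ into \emph{parts}: its opening gate, its closing gate, and the
top-level dot gates and blocks of each branch. By Lemma \ref{word} the number of parts is
bounded by an absolute constant. We add the resets needed to isolate every part. For a part
that is a single gate, this costs at most $\delta$.

Let $\mathcal B'$ be a part that is a block. Consider one of its gates, at step $t$, and let
$d$ be the distance from $t$ to the nearer of the first and last steps of $\mathcal B'$.
Suppose that an auxiliary site of this gate has lag $\Delta$ and a previous user in another
part. If that user acts before the first step of $\mathcal B'$, then $\Delta\ge d$.
Otherwise it lies in another branch of $\mathcal B$. The two gates share a site, so their
outputs are within spatial distance $4R$. Follow our output back along the wire to time
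$t-\Delta$ and apply Lemma \ref{emb}(ii). This gives
$R\Delta+4R\ge(d-\Delta)_+^{5/12}$. In both cases $\Delta\ge cd^{5/12}-C$. By Lemma
\ref{emb}(iii), $\mathcal B'$ has at most $n(d+2)^2$ gates at step $t$. So isolating
$\mathcal B'$ costs at most
\[
C\delta\sum_{d\ge0}(d+2)^2e^{-cd^{5/12}}\le C\delta,
\]
whatever its length.

Next we idealize all parts that are single gates, and the closing gates of the other parts.
This costs another $C\delta$. Each part now receives aligned inputs and is driven by its own
randomness. Condition on the common direction produced by the opening gate of $\mathcal B$.
By Lemma \ref{gate}(c) and the induction hypothesis, the $n$ directions that enter the
geodesic mean of the closing gate are independent. They are centred at the common direction,
with errors at most $(m+4)v+C\delta\le2mv$. By Lemma \ref{mean}, and after undoing the new
modifications, the error of $\mathcal B$ is at most
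\[
\frac{15}{n}\cdot2mv+C\delta\le\frac v2+C\delta\le v .
\]
The argument includes the initial case, in which no part is a block.

A wire is a series of at most one block and $Q^{15}$ dot gates. Isolating these parts in the
same way gives an error of at most $v+C\delta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The network}

Fix a large integer $k_0$. For $k\ge k_0$ put
\[
T_k=2^{\lceil k/2\rceil},\qquad g_k=\lceil2^{0.48k}\rceil,\qquad s_k=2^{0.42k},\qquad
b_k=32^{\lfloor(k-k_0)/100\rfloor}.
\]
The ratios $T_k^{5/6}/s_k$, $b_ks_k/g_k$ and $g_k/T_k$ tend to zero as $k_0\to\infty$,
uniformly in $k\ge k_0$.

\medskip\noindent\textbf{Cells.}
Let $\iota_k$ be the first or the second unit vector of $\R^2$, according to the parity of
$k$. Put $A_{k_0-2}=A_{k_0-1}=16T_{k_0}$, and for $k\ge k_0$ put $A_k=2A_{k-2}+g_k$ and
$L_k=A_{k-2}+g_k$. Then $8T_k\le L_k\le CT_k$. A \emph{cell of level} $k\ge k_0-1$ is a
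rectangle with integer centre and half-sides $A_k$ along $\iota_k$ and $A_{k-1}$ along
$\iota_{k+1}$. For $k\ge k_0$ it has two \emph{children}. These are the cells of level $k-1$
centred at $\pm L_k\iota_k$ from its centre, and they are separated by a strip of width
$2g_k$.

Choose a sequence of cells, each a child of the next, with the signs in the order
$+,+,-,-,\dots$. We use only these cells and their descendants. For large $k$, the member of
level $k$ contains $[-cT_k,cT_k]^2$. The cells of level $k_0-1$ cover a fraction at least
$1-\sum_{k\ge k_0}g_k/A_k$ of every cell. The union of the tiles indexed by one cell of level
$k_0-1$ is called a \emph{domain}, and $\Lambda$ is the union of all domains. For large $k_0$
its lower density is at least $1-\varepsilon$.

\medskip\noindent\textbf{Stations and nodes.}
A \emph{station of level} $k\ge k_0$ is a pair $(a,t)$, where $a$ is the centre of a cell of
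level $k$ and $t\ge0$ is a multiple of $T_k$. For $k=k_0$ we require $t>0$. The station has
$b_k$ \emph{nodes}, the points $(a+\lfloor is_k\rfloor(1,1),t)$ with $0\le i<b_k$.

For $k>k_0$, join each station $(a,t_0)$ by straight \emph{segments of level $k$} to all
stations $(a',t_1)$ such that $a'$ is the centre of a child and $t_0<t_1\le t_0+T_k$. At most
four segments leave a station. Their velocities are parallel to $\iota_k$, have norms between
$8$ and $C$, and differ pairwise by at least $8$. Exactly one segment arrives at each station
with positive time.

\medskip\noindent\textbf{Edges.}
Consider a segment $t\mapsto(\bar\gamma(t),t)$ of level $k$, and let
$p=b_k/b_{k-1}\in\{1,32\}$. For $i=pi'+j$ with $0\le j<p$, we connect node $i$ of its first
station to node $i'$ of its last one along the path
\[
\gamma_i(t)=\lfloor\bar\gamma(t)+\lambda_i(t)(1,1)\rfloor .
\]
The continuous function $\lambda_i$ equals $is_k$ on the first third of $[t_0,t_1]$, is
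linear on the second third, and equals
$i's_{k-1}+j\min\{s_{k-1}/32,\,8(t_1-t)\}$ on the last third. We lay a wire along $\gamma_i$
on $[t_0+1,t_1-1]$. The wire together with its two end nodes is an \emph{edge} of level $k$.

Each node of level greater than $k_0$ has an \emph{emitting gate}, from the node to the first
points of its outgoing wires. Each node with positive time has a \emph{receiving gate}, from
the last points of its incoming wires to the node. All paths have steps bounded by an
absolute constant, so all gates have a range $R$ that does not depend on $k_0$.

\begin{lemma}\label{sep}
Let $k_0$ be large. All edges stay at spatial distance greater than $R$ from the cells of
level $k_0-1$. If $z=(a,t)$ lies on an edge of level $k$ and $z'=(a',t')$ lies on another
edge, then
\[
\|z-z'\|\ge c\min(s_k,|t-t_*|).
\]
Here $t_*$ is the time of the common node of the two edges, and $|t-t_*|=\infty$ if they have
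none. In particular the edges form a circuit.
\end{lemma}

\begin{proof}
An edge of level $k$ stays within $Cb_ks_k$ of its segment, by Lemma \ref{emb}(i). The
segment stays at spatial distance at least $g_{k-1}$ from all cells of level $k-2$. This
proves the first assertion, and the second one when the levels differ by two or more. For
levels differing by at most one there are three cases.

\emph{The segments have no common station.} Their spatial projections are $cT_k$ apart unless
they share an endpoint. If they share only one endpoint, they are perpendicular or opposite,
and the two segments visit it at times $cT_k$ apart. If the projections coincide, the
segments start at least $T_k$ apart and last between $T_k/2$ and $T_k$. They then visit each
position at times at least $T_k/2$ apart. In all these situations $\|z-z'\|\ge cT_k$.

\emph{One segment ends at the station where the other starts.} The time of this station lies
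between $t$ and $t'$. If the edges share a node, then $|t-t'|\ge|t-t_*|$. If not, their nodes
in this station are $cs_k$ apart, so $\|a-a'\|+R|t-t'|\ge cs_k$.

\emph{The segments start at the same station, at time $t_0$.} By following the later point
back along its edge, we may assume that $t=t'$, at the price of a smaller $c$. We claim that
before rounding the two paths are at least $\min(s_{k-1}/32,8|t-t_*|)$ apart. On a common
segment this is read off from the $\lambda_i$. Distinct segments are at least $8(t-t_0)$
apart along $\iota_k$. Up to time $t_0+T_{k-1}/3$ the two offsets $\lambda_i$ are constant.
They are either equal, in which case $t_*=t_0$, or they separate the paths by at least $s_k$
along $\iota_{k+1}$. After that time the distance between the segments is much larger than
$b_ks_k$. This proves the claim. By Lemma \ref{emb}(i), rounding and the widths of the two
wires remove at most half of this distance when $t\ne t_*$.
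\end{proof}

We realize this circuit as in Section 4, starting from $\sigma\equiv e$. Nodes at time $0$
are given the value $e$. In Section 6.3 we add pulses on the domains, and one \emph{transfer}
for each node of level $k_0$. A transfer takes place in the step after its node, and uses
street sites only in the last phase and within $C(k_0)$ tiles of the node. It counts as a
gate when previous users are determined. Lemma \ref{gate} is not affected by these additions.

\subsection{The values of the nodes}

\begin{prop}\label{node}
Let $v$ be small, and let $\delta$ be small enough in terms of $v$ and $k_0$. Then the value
$Y$ of every node of level $k_0$ satisfies $1-\E\,Y\cdot e\le801v$.
\end{prop}

\begin{proof}
Constants in this proof may depend on $k_0$. The given node and its ancestors along edges
form a finite tree $\mathcal T$, with at most $b_k$ nodes of level $k$ and with leaves at
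time $0$. We assign every gate to a node. Emitting gates, receiving gates and transfers are
assigned to their own nodes. A gate of a wire is assigned to the end node that is nearer in
time, and to the earlier one in case of a tie.

\emph{Step 1: separating the subtrees.} For each gate assigned to a node of $\mathcal T$,
other than the transfer, we reset the auxiliary sites whose previous user is assigned to
another node and does not lie on the same wire. Let the node have level $k$. We claim that
these sites have lag at least $cs_k-C$. If the two gates belong to distinct edges with a
common node, one of them is $cT_k$ steps away from that node, and Lemma \ref{sep} applies.
It also applies if the edges have no common node. If they belong to the same edge, one is an
emitting gate, a receiving gate or a transfer, and they are $cT_k$ steps apart. This proves
the claim. At most $2^{Ck}$ gates are concerned at level $k$, so the total cost is at most
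$C\delta\sum_k2^{Ck}e^{-cs_k}\le C\delta$.

In the modified process, the value $Y_z$ of a node $z\in\mathcal T$ depends only on the gates
assigned to $z$ and its ancestors. Distinct parents of a node have disjoint sets of
ancestors, so their values are independent. The process is invariant under the orthogonal
maps that fix $e$. Hence $Y_z$ is centred at $e$, with some error $\epsilon_z$.

\emph{Step 2: a recursion.} Let $z$ have parents $z_1,\dots,z_p$. To estimate $\epsilon_z$,
we isolate separately each emitting gate of the $z_i$, each of the $p$ wires, and the
receiving gate of $z$. Consider a gate of one of these wires, $d$ steps from the nearer end
node. A site that has to be reset has lag at least $c\min(s_k,d)-C\ge cd^{5/6}-C$, by Lemma
\ref{sep}. This also holds if its previous user is the emitting gate or does not exist. By
Lemma \ref{emb}(iii), the cost is $C\delta$. At a further cost $C\delta$ we idealize these
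emitting and receiving gates, the last gates of the wires, and the pulses that define the
$Y_{z_i}$. None of this changes the joint law of the $Y_{z_i}$.

Proposition \ref{wire} and Lemmas \ref{gate}(c) and \ref{mean} now give
\[
\epsilon_z\le\kappa\big(\max_i\epsilon_{z_i}+3v\big)+v,\qquad
\kappa=\begin{cases}1,&p=1,\\ 1/2,&p=32,\end{cases}
\]
provided the term in parentheses is at most $u_{32}$. Take $803v\le u_{32}$. The leaves have
error $0$, and $p=32$ once in every $100$ levels. By induction from the leaves,
$\epsilon_z\le403v$ whenever $p=32$, and $\epsilon_z\le800v$ always. Undoing Step 1 adds at
most $C\delta\le v$.
\end{proof}

\subsection{Passing the direction to the domains}

Each cell of level $k_0$ contains two domains. The nodes at its centre serve them
alternately, so each domain $\Gamma$ is served every $2T_{k_0}$ steps. The transfer from a
node to $\Gamma$ is defined as follows. During the step after the node, its square receives
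holding pulses until two slots remain. In the first of these, a holding pulse joins the
square and then a straight path of street sites that leads up to $\Gamma$. In the last slot
this enlarged set is joined site by site, $\Gamma$ is joined site by site, and the two
classes are joined. In every other slot $\Gamma$ receives a holding pulse.

This adds finitely many pulses up to translation, and we include them in the choices of Lemma
\ref{gate}. Thus idealizing them during one step costs $O(\delta)$, and ideal holding for one
step is a channel of error at most $\delta$. The path has at most $C(k_0)\ell$ sites. Adding
it therefore moves the ideal direction of the square by at most $C(k_0)/\ell$, whatever its
spins are. In the final join the enlarged set has a relative weight of at least
$\beta=\beta(k_0)>0$, uniformly in $\ell$.

Fix a domain $\Gamma$, an integer $F$, and a real time $t\ge h$. (For $t<h$ the spins have
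only been free, and there is nothing to prove.) Let $\bar t\le t$ be the start of the last
slot that begins by time $t$. Consider a time window that ends at $\bar t$, has length
$O(FT_{k_0})$ steps and contains the last $F$ completed transfers to $\Gamma$. If there are
fewer than $F$, the window starts at time $0$. In this window we idealize the pulses on
$\Gamma$, those of the transfers, and those that define the values of the serving nodes. The
cost is $C(k_0,F)\delta$.

In the modified process, let $D$ be the $L^2$ norm of the geodesic distance from the
direction of $\Gamma$ to $e$. Write $o(1)$ for quantities that tend to zero as $\delta\to0$
and $\ell\to\infty$, with $k_0,F,v$ fixed. Between two transfers, $D$ increases by $o(1)$.
By Proposition \ref{node}, the direction brought by a transfer is within $C\sqrt v+o(1)$ of
$e$ in $L^2$. By \eqref{tri}, a transfer replaces $D$ by at most
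$(1-\beta)D+C\sqrt v+o(1)$. At the end of the window, therefore,
\[
D\le\pi(1-\beta)^F+C\beta^{-1}\sqrt v+o(1).
\]

Let $V\supset\Gamma$ be the set on which the pulse starting at $\bar t$ acts. At time
$\bar t-h$ it consists of one or two aligned sets: $\Gamma$, and possibly the enlarged square
of a transfer. Let $r\in(0,1)$. Choose $F$ large and $v$ small, then $\delta$ small, then
$\ell$ large, then $h$ small. With probability at least $1-r$, all spins of $V$ are then
within $r$ of $e$ at time $\bar t$, in the unmodified process as well. Finally choose the
durations of the pulses and $J$. By Lemma \ref{pulse}(ii), these spins stay within $2r$ of $e$
throughout the slot, with probability at least $1-2r$. Afterwards they are free for a time at
most $h$ before $t$. Hence
\[
\E\,\sigma_x(t)\cdot e\ge1-Cr-Nh\qquad\text{for }x\in\Gamma .
\]
No choice depends on $\Gamma$, $t$ or $e$, and any larger $J$ will do. There are finitely many
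types of pulses, so the switching times lie in a discrete set whose period is one cycle.
Theorem \ref{main} follows. \qed

\section{Spin waves and the proof of Theorem \ref{nogo}}

\begin{proof}[Proof of (i)]
We apply the classical spin-wave deformation \cite{Pf} in the space-time plane. Take $x=0$
and fix $t\ge2$. Let $e^{A}$ be a rotation by $\pi$ in a plane that contains
$\E\sigma_0(t)$, with $A$ antisymmetric and of norm $\pi$. Put
\[
\chi_y(s)=\Big(1-\frac{\log(1+|y|+t-s)}{\log(1+t)}\Big)_+,\qquad
\sigma'_y(s)=e^{\chi_y(s)A}\sigma_y(s).
\]
Then $\sigma'(0)=\sigma(0)$ and $\E\sigma'_0(t)=-\E\sigma_0(t)$. The process $\sigma'$ solves
\eqref{sde}, driven by rotated Brownian motions, with an additional tangent drift $f_y$. This
drift vanishes for $|y|>t+1$ and satisfies
\[
|f_y(s)|\le C\Big(|\dot\chi_y(s)|+\sum_{y'\sim y}|\chi_{y'}(s)-\chi_y(s)|\Big)
\le\frac{C}{(1+|y|+t-s)\log(1+t)} .
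\]
Thus $\int_0^t\sum_y|f_y|^2ds\le C/\log t$. By Girsanov's theorem and Pinsker's inequality,
the laws of $\sigma_0(t)$ and $\sigma'_0(t)$ differ by at most $C(\log t)^{-1/2}$ in total
variation.
\end{proof}

\begin{proof}[Proof of (ii)]
Take $x=0$, and let $p$ solve the adjoint equation
\[
-\dot p_y(s)=\sum_{y'\sim y}J_{yy'}(s)\big(p_{y'}(s)-p_y(s)\big),\qquad p(t)=\delta_0 .
\]
Each $p(s)$ is a probability vector, and by duality
$\E\phi_0(t)^2=2\int_0^t\sum_yp_y(s)^2ds$. We use Davies' weighted estimate \cite{Dav}. For
$w_y=e^{\alpha|y|}$ with $0<\alpha\le1$, the identity
\[
(p_{y'}-p_y)(w_{y'}^2p_{y'}-w_y^2p_y)=(w_{y'}p_{y'}-w_yp_y)^2-(w_{y'}-w_y)^2p_yp_{y'}
\]
and Gronwall's lemma give $\sum_yw_y^2p_y(t-u)^2\le e^{C\alpha^2u}$. Take
$\alpha=\sqrt{(\log u)/u}$ with $u$ large. By the Cauchy--Schwarz inequality, at least half
of the mass of $p(t-u)$ lies within $C\sqrt{u\log u}$ of the origin. Hence
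$\sum_yp_y(t-u)^2\ge c/(u\log u)$, and integration in $u$ completes the proof.
\end{proof}

\begin{remark}
In the harmonic equation, symmetric couplings spread information only diffusively. On the
sphere, a spin that has been free for a long time is nearly uniform, and joining it to a large
aligned cluster causes only a small unbiased error. Ordered clusters can therefore grow and
travel at positive speed. This is where compactness enters the proof of Theorem \ref{main}.
\end{remark}

\end{document}
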